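\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{protocol}{Algorithm}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\score}{\operatorname{score}}

\title{Private information retrieval with\\ sublinear extra storage and work}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In private information retrieval, a client reads one bit of a replicated $n$-bit database without revealing its position to any server. Servers that hold only the database must inspect linearly many bits per query. Beimel, Ishai and Malkin showed in 2000 that precomputed extra bits reduce this work, and asked how much can be saved with linearly many of them. Existing schemes with a constant number of servers need superlinear storage to save a polynomial factor. We show that polynomially fewer than $n$ extra bits are enough. For every $\eps>0$, two servers with $O(n^{\eps})$ extra bits achieve work $O(n^{1-\delta})$ for some $\delta>0$. Likewise, a constant number of servers with $O(n^{1-\delta})$ extra bits achieve work $O(n^{\eps})$. By the known lower bound, neither statement holds with $n^{o(1)}$ in place of $n^\eps$. We also obtain the two-server work $O(n^{0.82})$, previously known with $\Theta(n\sqrt{\log n})$ extra bits, with $O(n^{1-\delta})$ extra bits. All schemes are perfectly correct and perfectly private, and the client keeps no state. They rest on the layered interpolation sets used for exact operator inference: only the sparsely populated layers of a table are stored, and the others are inferred from the database when needed.
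\end{abstract}

\noindent\textbf{Key words.} private information retrieval, preprocessing, succinct data structures, multivariate interpolation

\smallskip
\noindent\textbf{MSC codes.} 68P20, 68P05, 94A60, 65D05

\tableofcontents

\section{Introduction}

A query to a remote database tells its operator what the user is interested in. Private information retrieval (PIR) prevents this leak \cite{CGKS}. With unconditional privacy, a single server must send the entire $n$-bit database, but two non-communicating servers can do with far less. The amount of communication has been studied intensively; see \cite{WY,DG} and the recent preprint \cite{PSM}.

A second cost is the work of the servers, that is, the number of stored bits they inspect per query. Beimel, Ishai and Malkin \cite{BIM} showed that this work is linear in $n$ if the servers hold only the database. They therefore allowed the servers to precompute extra bits. With polynomially many extra bits, they reduced the work of $k$ servers to $O(n^{1/k+\eps})$. They also proved that the product of extra storage and work is $\Omega(n)$, and asked how much work can be saved with only linearly many extra bits.

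Later research has brought the storage close to linear. Storage $n^{1+o(1)}$ and work $n^{o(1)}$ are possible with one server under a cryptographic assumption \cite{LMW}, and unconditionally with a growing number of servers \cite{LLFP,GLMDS}. High-rate multiplicity codes \cite{KSY} give $o(n)$ extra bits and work $n^\eps$, but with polynomially many servers. The closest result to ours is due to Henzinger and Ragavan \cite{HR}. Their two servers store a table of $\Theta(n\sqrt{\log n})$ bits and have work $O(n^{0.82})$. A separate line of work saves server storage by giving every client a secret, individually prepared hint \cite{CK,ISW}. We do not allow such hints.

However, the constant-server schemes with polynomial savings all read from a table that is larger than the database by an unbounded factor. Cutting the database into pieces does not resolve this, because a bounded factor is only reached for pieces of bounded size, and these give bounded savings. To our knowledge, no scheme with a constant number of servers has combined $O(n)$ extra bits with work $O(n^{1-\delta})$. The lower bound leaves much more room: it does not exclude polynomial savings from as few as $n^{\eps}$ extra bits.

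In this work, we show that such savings are possible, by three constructions.
\begin{itemize}
\item Two servers with $O(n^\eps)$ extra bits achieve work $O(n^{1-\delta})$ (Theorem \ref{thm:few}).
\item Two servers with $O(n^{0.99993})$ extra bits achieve work $O(n^{0.82})$. Alternatively, both quantities can be $O(n^{0.955})$ (Theorem \ref{thm:two}).
\item A constant number of servers with $O(n^{1-\delta})$ extra bits achieve work $O(n^\eps)$, even if any fixed number of them collude (Theorem \ref{thm:many}).
\end{itemize}
Here $\eps>0$ is arbitrary and $\delta$ is polynomial in $\eps$. For the question of \cite{BIM}, this means that a constant number of servers can save all but a factor $n^\eps$ of the work with linearly many extra bits, and even with far fewer. Together with the lower bound, it also characterizes when polynomial savings are possible (Corollary \ref{cor:iff}). We do not determine the best exponents.

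Our starting point is the exact operator inference of Rosenberger, Sanderse and Stabile \cite{RSS}. They recover a polynomial from a minimal set of values, taken on layers whose $j$-th member consists of the sums of $j$ unit vectors. To separate the layers, they multiply a polynomial that interpolates within one layer by a univariate polynomial that vanishes on other layers. We use a product of this form to isolate a database bit from its neighbours. We also treat the database itself as the minimal data of a polynomial, so that nearby layers of its table can be inferred instead of stored.

Several further ingredients are borrowed. The queries and answers of our second scheme are those of \cite{BIM,HR}. The third scheme combines the protocol of Woodruff and Yekhanin \cite{WY} with multiplicity codes \cite{KSY}. Treating the rare strings with many exceptional coordinates separately is a known device in upper bounds on matrix rigidity \cite{AW,Alman,Kivva}. What is new is the pair of correlated queries in the first scheme, and the way the other two avoid storing their tables.

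Section \ref{sec:prelim} describes the model, the interpolation layers and the lower bound. Section \ref{sec:main} presents the three schemes. Section \ref{sec:num} evaluates their costs in examples, and Section \ref{sec:concl} lists the questions that remain. The analysis of the third scheme is in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

We use the model of \cite{BIM}. We write $[b]=\{1,\dots,b\}$. Constants in $O(\cdot)$ may depend on the fixed parameters of a scheme, and $\tilde O(\cdot)$ also hides powers of $\log n$.

\subsection{Private information retrieval with preprocessing}

Each of $k$ servers holds the database $x\in\{0,1\}^n$ and the same string $E(x)$ of $R$ \emph{extra bits}, a deterministic function of $x$. A client with index $i$ draws random bits and sends one query to each server. Each server inspects some bits of $x$ and $E(x)$ and returns an answer, deterministically. From the answers, the client must always recover $x_i$.

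The scheme is \emph{$t$-private} if the joint distribution of any $t$ queries does not depend on $i$, and \emph{private} if it is $1$-private. Its \emph{work} $W$ is the total number of inspected bits, maximized over $x$, $i$ and the random bits. A database may be padded with zeros, which are neither stored nor inspected.

\subsection{Interpolation on layers}

Let $\mathbf e_1,\dots,\mathbf e_m$ be the unit vectors of $\Z^m$. As in \cite{RSS}, the $j$-th \emph{layer} is
\begin{equation}
\mathcal X^j:=\{\mathbf e_{c_1}+\dots+\mathbf e_{c_j}\mid c_1,\dots,c_j\in[m]\},\qquad \mathcal X^0:=\{0\}.
\end{equation}
A homogeneous polynomial of degree $j$ is determined by its values on $\mathcal X^j$ \cite{Nicolaides,RSS}. Lemma \ref{lem:layer} gives the version for prime fields that we need.

The 0-1 vectors in $\mathcal X^j$ are the indicator vectors of the $j$-element sets. To separate the layer $0$ from the next $D$ layers, we use the univariate polynomial
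\begin{equation}\label{eq:psi}
\psi_D(d):=\sum_{l=0}^D(-1)^l\binom dl,\qquad \psi_D(0)=1,\quad \psi_D(1)=\dots=\psi_D(D)=0 .
\end{equation}
The stated values follow from the binomial expansion of $(1-1)^d$.

To count points in layers, let $H$ be the binary entropy function. For $0<\theta\le 1/2$, a Hamming ball of radius $\theta h$ in $\{0,1\}^h$ has at most $2^{H(\theta)h}$ points. We also use $\sum_{l\le D}\binom bl\le(eb/D)^D$ for $1\le D\le b$.

\subsection{Insufficient extra storage}

The following bound is due to Beimel, Ishai and Malkin \cite{BIM}. We include a proof for the model above.

\begin{theorem}[Lower bound on extra storage and work]\label{thm:lower}
Every private scheme satisfies $W\ge\frac12\lfloor n/(R+1)\rfloor$.
\end{theorem}

\begin{proof}
Fix $G=\lfloor n/(R+1)\rfloor$ disjoint groups of $R+1$ database positions. Call a group $I$ ambiguous for $x$ if some $x'\neq x$ agrees with $x$ outside $I$ and has $E(x')=E(x)$. Given the bits outside $I$, at most $2^R$ of the $2^{R+1}$ completions have a value of $E$ of their own. Hence some $x$ has at least $G/2$ ambiguous groups.

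For such a group $I$, choose $i\in I$ with $x_i\ne x_i'$. In every run on $x$ with index $i$, some server inspects a position in $I$, since otherwise the run on $x'$ would give the same output. So the probabilities that the individual servers inspect $I$ add up to at least $1$. By privacy, these probabilities are the same for every index. Summing over the ambiguous groups gives the claim.
\end{proof}

Thus $R=n^{o(1)}$ forces $W\ge n^{1-o(1)}$, and $W=n^{o(1)}$ forces $R\ge n^{1-o(1)}$.

\section{Retrieval with sublinear extra storage}\label{sec:main}

In Section \ref{sec:few}, we make the extra storage as small as $n^\eps$. In Section \ref{sec:two}, we spend more storage to reduce the work of two servers. In Section \ref{sec:many}, we add servers to make the work as small as $n^\eps$.

\subsection{Two servers with few extra bits}\label{sec:few}

Fix $M\ge2$. Let $b$ be the smallest positive multiple of $M$ with $M^b\ge n$, so that $M^b=O(n)$, and let $D:=b/M$. We index the database by strings $y\in\Z_M^b$ and compute with its bits in $\F_2$. The extra bits are the parities
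\begin{equation}\label{eq:hints}
X(U,a):=\sum_{y:\;y_U=a}x_y,\qquad U\subset[b],\quad |U|\le 2D,\quad a\in\Z_M^U,
\end{equation}
where $y_U$ is the restriction of $y$ to $U$.

From these parities, the client will obtain the sum of $x_i$ and many other bits. It must then fetch the other bits without revealing $i$. For this purpose, each query assigns the scores $0,\dots,M-1$ to the $M$ symbols of every coordinate. A server returns the bits whose index has an unusually high total score. Each assignment is uniformly random, but the two are correlated.

\begin{example}\label{ex:scores}
Let $M=3$ and consider one coordinate. List the three symbols in the order of their scores $0,1,2$ at the first server. The scores at the second server depend on the wanted symbol, which is marked in bold:
\[
\begin{array}{c|c|c}
\text{first server}&\text{second server}&\text{sum}\\\hline
(\mathbf 0,1,2)&(\mathbf 1,2,0)&(\mathbf 1,3,2)\\
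(0,\mathbf 1,2)&(2,\mathbf 0,1)&(2,\mathbf 1,3)\\
(0,1,\mathbf 2)&(0,1,\mathbf 2)&(0,2,\mathbf 4)
\end{array}
\]
The wanted symbol has the average sum $2$, as privacy requires. In the first two rows, however, replacing it by any other symbol increases the sum. Only the last row is an exception.
\end{example}

In general, a query is a tuple $\pi=(\pi_1,\dots,\pi_b)$ of permutations of $\Z_M$. Given $\pi$ and the index $i$, let $i_c^*$ be the symbol with $\pi_c(i_c^*)=\pi_c(i_c)+1$. We define the second query $\pi'$ by
\begin{equation}\label{eq:piprime}
\pi_c'(a):=\begin{cases}
-1-\pi_c(i_c^*)&\text{if }a=i_c,\\
-1-\pi_c(i_c)&\text{if }a=i_c^*,\\
-1-\pi_c(a)&\text{otherwise.}
\end{cases}
\end{equation}
The exceptional case of Example \ref{ex:scores} then occurs in a fraction $1/M$ of the coordinates on average. To make this fraction exact, we use Knuth's balancing argument \cite{Knuth}. Let $\mathcal S\subset\Z_M^b$ be the set of vectors of the form $(a,\dots,a,a',\dots,a')$. It satisfies $\mathcal S=-\mathcal S$ and $|\mathcal S|\le M^2(b+1)$.

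\begin{lemma}[Balancing]\label{lem:balance}
For every $u\in\Z_M^b$ there is $v\in\mathcal S$ such that $u_c+v_c=-1$ for exactly $D$ coordinates $c$.
\end{lemma}

\begin{proof}
The numbers of such coordinates for the $M$ constant vectors $v$ add up to $b$. So one constant vector gives at least $D$ and one gives at most $D$. Change the first into the second from left to right. All intermediate vectors lie in $\mathcal S$, and the number changes by at most one in each step.
\end{proof}

Let $\langle a\rangle\in\{0,\dots,M-1\}$ be the representative of $a\in\Z_M$. We set
\begin{equation}
\score_{\pi,v}(y):=\sum_{c=1}^b\langle\pi_c(y_c)+v_c\rangle,\qquad T:=\frac{b(M-1)+D}{2},
\end{equation}
and
\begin{equation}
\mathcal A(\pi):=\{y\in\Z_M^b\mid \score_{\pi,v}(y)>T\text{ for some }v\in\mathcal S\}.
\end{equation}

It remains to choose the sum of bits that the client takes from \eqref{eq:hints}. For a set $P\subset[b]$ of size $D$, let $d(y)$ be the number of coordinates $c\notin P$ with $y_c\neq i_c$. This is the layer that contains the pattern of disagreements between $y$ and $i$ outside $P$. Following the product ansatz of \cite{RSS}, we define
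\begin{equation}\label{eq:g}
g(y):=\mathbf 1[y_P=i_P]\;\psi_D(d(y))\bmod 2 .
\end{equation}
With $P$ the set of exceptional coordinates, the first factor removes the strings that could lose score there. The second removes the strings that are too close to $i$ to gain enough score elsewhere.

\begin{protocol}[Retrieval with few extra bits]\label{alg:few}\leavevmode
\begin{enumerate}
\item The client draws $\pi$ uniformly. It sends $\pi$ to the first server and $\pi'$ from \eqref{eq:piprime} to the second.
\item The first server returns all extra bits and $(x_y)_{y\in\mathcal A(\pi)}$. The second returns $(x_y)_{y\in\mathcal A(\pi')}$.
\item By Lemma \ref{lem:balance}, the client finds $v\in\mathcal S$ such that $P:=\{c\mid\pi_c(i_c)+v_c=-1\}$ has size $D$.
\item With $g$ from \eqref{eq:g}, the client outputs
\begin{equation}\label{eq:output}
\sum_y g(y)x_y+\sum_{y\neq i,\ g(y)=1}x_y .
\end{equation}
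\end{enumerate}
\end{protocol}

\begin{theorem}[Polynomial savings from $n^\eps$ extra bits]\label{thm:few}
Let $0<\eps\le1/2$, $M=\lceil6/\eps\rceil$ and $\delta=1/(2M^4\ln M)$. Then Algorithm \ref{alg:few} is a private two-server scheme with $O(n^\eps)$ extra bits. Its work and communication are $O(n^{1-\delta})$.
\end{theorem}

\begin{proof}
\emph{Privacy.} The first query is uniform. For fixed $i$, the map $\pi_c\mapsto\pi'_c$ is injective. Indeed, $i_c^*$ is the symbol with $\pi_c'(i_c^*)=\pi_c'(i_c)+1$, and once $i_c^*$ is known, \eqref{eq:piprime} can be solved for $\pi_c$. Hence the second query is uniform as well.

\emph{Correctness.} Since $g(i)=1$, the expression \eqref{eq:output} equals $x_i$. We show that the client knows both sums. The number $\binom{d(y)}{l}$ counts the $l$-element sets $U\subset[b]\setminus P$ on which $y$ differs from $i$ in every coordinate. Therefore
\begin{equation}\label{eq:fromhints}
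\sum_yg(y)x_y=\sum_{\substack{U\subset[b]\setminus P\\|U|\le D}}\;\;\sum_{\substack{a\in\Z_M^U\\ a_c\ne i_c\text{ for all }c\in U}}X\bigl(P\cup U,(i_P,a)\bigr),
\end{equation}
and all terms on the right are extra bits.

For the second sum, let $y\ne i$ and $g(y)=1$. Then $y_P=i_P$, so $d(y)\ge1$, and \eqref{eq:psi} gives $d(y)>D$. Consider
\[
\sigma_c:=\langle\pi_c(y_c)+v_c\rangle+\langle\pi_c'(y_c)-v_c\rangle,\qquad u_c:=\langle\pi_c(i_c)+v_c\rangle .
\]
By \eqref{eq:piprime}, there are four cases.
\begin{itemize}
\item If $c\in P$, then $y_c=i_c$ and $u_c=M-1$. So $\sigma_c=u_c+\langle-2-u_c\rangle=2M-2$.
\item If $c\notin P$ and $y_c=i_c$, then $u_c\le M-2$. So $\sigma_c=u_c+(M-2-u_c)=M-2$.
\item If $c\notin P$ and $y_c=i_c^*$, then $\sigma_c=(u_c+1)+(M-1-u_c)=M$.
\item In the remaining case, $\sigma_c=M-1$.
\end{itemize}
Using $DM=b$, we obtain
\begin{align*}
\score_{\pi,v}(y)+\score_{\pi',-v}(y)&\ge D(2M-2)+(b-D)(M-2)+d(y)\\
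&=b(M-1)+d(y)>2T.
\end{align*}
One of the two scores exceeds $T$. Since $v,-v\in\mathcal S$, the bit $x_y$ is contained in one of the answers.

\emph{Costs.} The number of extra bits is at most
\[
M^{2D}\sum_{l\le2D}\binom bl\le M^{2D}\Bigl(\frac{eM}2\Bigr)^{2D}\le M^{6D}=(M^b)^{6/M}=O(n^\eps).
\]
For fixed $\pi$ and $v$ and uniform $y$, the score is a sum of $b$ independent uniform elements of $\{0,\dots,M-1\}$. The threshold $T$ exceeds its mean by $b/(2M)$. Hoeffding's inequality \cite{Hoeffding} gives, for every $\pi$,
\[
|\mathcal A(\pi)|\le M^2(b+1)\,M^b\exp\Bigl(-\frac{b}{2M^2(M-1)^2}\Bigr)=O\bigl(M^be^{-b/(2M^4)}\bigr)=O(n^{1-\delta}).
\]
The servers inspect only the bits they return, $\eps\le1-\delta$, and the queries have $O(\log n)$ bits.
\end{proof}

Note that the servers in this scheme only copy stored bits. Moreover, the extra bits are the same for all clients and all queries, so they can be published once.

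\subsection{Two servers with less work}\label{sec:two}

For smaller work, we let the servers return values of a polynomial. Let $h$ be the smallest positive multiple of $4$ with $\binom h{h/2}\ge n$, so that $2^h=O(n\sqrt{\log n})$. We identify subsets of $[h]$ with vectors in $\F_2^h$ and index the database by the sets of size $h/2$. As in \cite{BIM,HR}, we consider
\begin{equation}\label{eq:f}
f(z):=\sum_{|S|=h/2}x_S\prod_{c\in S}z_c=\sum_{S\subset z,\ |S|=h/2}x_S,\qquad z\in\F_2^h .
\end{equation}
The scheme of \cite{HR} stores all $2^h$ values of $f$. Most of them lie on layers close to the middle one, where they are cheap to infer.

\begin{example}
For $h=4$, the polynomial $f$ vanishes on the layers $0$ and $1$. On layer $2$, its values are the six database bits. On layer $3$, each value involves three bits, for instance $f(\{1,2,3\})=x_{\{1,2\}}+x_{\{1,3\}}+x_{\{2,3\}}$. Only the single value on layer $4$ involves the whole database.
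\end{example}

For $0<\gamma<1/4$, we therefore store $f(z)$ only if $|z|>h/2+\gamma h$.

\begin{protocol}[Retrieval from a partially stored table]\label{alg:two}\leavevmode
\begin{enumerate}
\item To retrieve $x_S$, the client draws $r\in\F_2^h$ uniformly. It sends $r$ to the first server and $r+S$ to the second.
\item Each server returns $f(z)$ for all $z$ within Hamming distance $h/4$ of its query. It reads $f(z)$ if this value is stored, and evaluates \eqref{eq:f} otherwise.
\item The client outputs $\sum_{U\subset S}f(r+U)$.
\end{enumerate}
\end{protocol}

\begin{theorem}[Two-server trade-off]\label{thm:two}
For $0<\gamma<1/4$, Algorithm \ref{alg:two} is a private two-server scheme with $\tilde O(n^{H(1/2-\gamma)})$ extra bits, work $\tilde O(n^{H(1/4+\gamma)})$ and communication $\tilde O(n^{H(1/4)})$.
\end{theorem}

\begin{proof}
Both queries are uniform. For $U\subset S$, the point $r+U$ has distance $|U|$ from $r$ and distance $h/2-|U|$ from $r+S$. So one of the servers returns $f(r+U)$.

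Consider the monomial of a set $S'\ne S$ in \eqref{eq:f}. It omits a variable in $S$, so its contributions to the output cancel in pairs. The monomial of $S$ equals $1$ at exactly one of the points $r+U$. Hence the output is $x_S$.

The stored points lie in the ball of radius $(1/2-\gamma)h$ around the set $[h]$, which gives the bound on the extra bits. If $f(z)$ is not stored, every set $S'$ in its sum \eqref{eq:f} has distance at most $\gamma h$ from $z$. Thus every bit that a server inspects belongs to a separate point within distance $(1/4+\gamma)h$ of its query. There are at most $2^{H(1/4+\gamma)h}$ such points. Finally, each answer has at most $2^{H(1/4)h}$ bits.
\end{proof}

As $\gamma\to0$, the exponent of the work tends to the exponent $H(1/4)\approx0.8113$ of \cite{HR}. The exponent of the extra storage stays below $1$.

\subsection{A constant number of servers with little work}\label{sec:many}

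The same principle gives arbitrarily small exponents of the work if more servers are available. We use a polynomial whose variables are divided into $O(\log n)$ blocks. In a single block, a table of values and low-order derivatives is only slightly larger than the number of coefficients. We select a minimal subset of this table that determines the polynomial, and call the other entries redundant.

The entries of the table for all blocks together fall into layers, according to the number of blocks in which they are redundant. Layer $0$ is the database. The low layers are inferred from it, and the high layers are small enough to be stored. Derivatives of higher order are inferred from lines whose directions are the points of $\mathcal X^j$.

\begin{theorem}[Work $n^\eps$ from sublinear extra storage]\label{thm:many}
Let $0<\eps\le1$, let $t\ge1$ be an integer, and set $m=\lceil4/\eps\rceil$. There is a $t$-private scheme with at most $2(2tm)^{30m}$ servers and $O(n^{1-\delta})$ extra bits, where
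\[
\delta=\frac1{12m^3}\ge\frac{\eps^3}{1500}.
\]
Its work and communication are $O(n^\eps)$.
\end{theorem}

The construction and the proof are given in Appendix \ref{app}.

\subsection{Necessary and sufficient extra storage}

Combining the constructions with the lower bound gives the following characterization.

\begin{corollary}[Conditions for polynomial savings]\label{cor:iff}
Let $a\ge0$, and consider private schemes with a constant number of servers.
\begin{enumerate}
\item A scheme with $R\le n^{a+o(1)}$ and $W\le n^{1-\Omega(1)}$ exists if and only if $a>0$. In that case two servers suffice.
\item A scheme with $W\le n^{a+o(1)}$ and $R\le n^{1-\Omega(1)}$ exists if and only if $a>0$.
\end{enumerate}
Moreover, for every function $k(n)\to\infty$ there is, for all large $n$, a private scheme with at most $k(n)$ servers, $o(n)$ extra bits and work $n^{o(1)}$.
\end{corollary}

\begin{proof}
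Theorem \ref{thm:lower} excludes $a=0$. Theorems \ref{thm:few} and \ref{thm:many} cover $a>0$.

For the last statement, apply Theorem \ref{thm:many} with $t=1$ and $\eps=1/l$. There are thresholds $n_1<n_2<\cdots$ such that, for $n\ge n_l$, this scheme has at most $k(n)$ servers, at most $n/l$ extra bits and work at most $n^{2/l}$. Use it for $n_l\le n<n_{l+1}$.
\end{proof}

\subsection{Remarks on running time}

The work counts inspected bits. On a random access machine, the running times of servers and client obey the same bounds up to powers of $\log n$. In all three schemes, the address of a stored bit is the rank of a string in an explicit set, which can be computed by counting completions of its prefixes.

In Algorithm \ref{alg:few}, the strings of high score are listed by a depth-first search that discards a prefix when no completion exceeds $T$. The sum \eqref{eq:fromhints} uses each extra bit at most once.

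In Algorithm \ref{alg:two}, let $f_c(z)$ be the part of the sum \eqref{eq:f} with $z\setminus S\subset[c]$. Then $f_h=f$ and
\[
f_c(z)=f_{c-1}(z)+\mathbf 1[c\in z]\,f_{c-1}(z\setminus\{c\}).
\]
Since $f_c$ vanishes below the middle layer, this recursion stays in the ball of radius $(1/4+\gamma)h$ around the query. Each of its values is computed once.

In Appendix \ref{app}, the bound on the work counts all terms of the sums that a server evaluates. Their coefficients are products of entries of tables of constant size. The client spends time polynomial in $\log n$ per received value.

\section{Numerical examples}\label{sec:num}

Table \ref{tab} evaluates the exponents of Theorem \ref{thm:two}, rounded upwards.

\begin{table}[ht]
\centering
\begin{tabular}{lcc}
\toprule
Two-server scheme&Exponent of extra storage&Exponent of work\\
\midrule
Henzinger and Ragavan \cite{HR}&$1$ (factor $\sqrt{\log n}$)&$0.8113$\\
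$\gamma=0.005$&$0.99993$&$0.8192$\\
$\gamma=0.05$&$0.9928$&$0.8813$\\
$\gamma=0.125$&$0.9545$&$0.9545$\\
$\gamma=0.2$&$0.8813$&$0.9928$\\
\bottomrule
\end{tabular}
\caption{Costs of Algorithm \ref{alg:two}.}\label{tab}
\end{table}

For a finite instance, take $h=40$ and $\gamma=0.1$. The database has $n=\binom{40}{20}\approx1.38\cdot10^{11}$ bits, and the complete table of $f$ would have about $7.98n$ bits. Algorithm \ref{alg:two} stores $\sum_{l\le15}\binom{40}l\approx0.61n$ extra bits. Each server inspects at most $\sum_{l\le14}\binom{40}l\approx0.32n$ bits and returns $\sum_{l\le10}\binom{40}l\approx0.009n$ bits.

The other two schemes are of asymptotic interest only. For example, Theorem \ref{thm:few} with $\eps=1/2$ gives $\delta\approx10^{-5}$. We have not optimized their constants.

\section{Conclusion}\label{sec:concl}

Private information retrieval with polynomially sublinear work does not require a table larger than the database. For two servers, any positive power of $n$ is a sufficient number of extra bits. For a constant number of servers, any positive power of $n$ can be reached as work while the extra storage remains polynomially sublinear.

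The exact trade-off is still open. Theorem \ref{thm:lower} allows $\delta$ to be as large as $\eps$, whereas our values are of order $\eps^4/\log(1/\eps)$ and $\eps^3$. We also do not know whether two servers with $O(n)$ extra bits can beat the exponent $H(1/4)$. Further questions are whether the number of servers in Theorem \ref{thm:many} can be made polynomial in $1/\eps$, and whether the communication in Theorem \ref{thm:few} can be made much smaller than the work.

\appendix

\section{Proof of Theorem \ref{thm:many}}\label{app}

We have $m=\lceil4/\eps\rceil$, so $4\le m\le5/\eps$. Set $s:=(2tm)^6$, and use Bertrand's postulate to choose a prime $q$ with
\begin{equation}\label{eq:q}
s^{5m}<q\le2s^{5m}.
\end{equation}
There is one server for each nonzero element of $\F_q$, hence at most $2(2tm)^{30m}$ servers.

For a polynomial $f$ and a multi-index $\alpha$, the Hasse derivative $\partial^\alpha f(p)$ is the coefficient of $u^\alpha$ in $f(p+u)$. These derivatives satisfy
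\begin{equation}\label{eq:hasse}
\partial^\alpha\partial^\beta f=\binom{\alpha+\beta}{\alpha}\partial^{\alpha+\beta}f .
\end{equation}

\subsection{Outline of proof}

Section \ref{app:layer} proves interpolation on one layer. Section \ref{app:block} constructs the table for one block and shows that derivatives of moderate order are short combinations of its entries. Section \ref{app:table} passes to many blocks and specifies the extra bits. Section \ref{app:protocol} gives the protocol and bounds its work.

\subsection{Homogeneous interpolation over a prime field}\label{app:layer}

Over the reals, the following statement is the homogeneous interpolation theorem used in \cite{RSS}, where it is derived from \cite{Nicolaides}.

\begin{lemma}[Interpolation on one layer]\label{lem:layer}
Let $0\le j<q$. The coefficients of a homogeneous polynomial of degree $j$ in $\F_q[u_1,\dots,u_m]$ are linear functions of its values on $\mathcal X^j$.
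\end{lemma}

\begin{proof}
The case $j=0$ is trivial. For $j\ge1$ and $v\in\mathcal X^j$, the polynomial
\[
L_v(u):=\prod_{c=1}^m\prod_{a=0}^{v_c-1}\bigl(ju_c-a(u_1+\dots+u_m)\bigr)
\]
is homogeneous of degree $j$. At $v'\in\mathcal X^j$, it has the value $j^j\prod_c\prod_{a<v_c}(v_c'-a)$. If $v'\ne v$, then $v_c'<v_c$ for some $c$, and the value is zero. If $v'=v$, the value is $j^j\prod_cv_c!$, which is nonzero in $\F_q$. So evaluation on $\mathcal X^j$ is surjective. Since $|\mathcal X^j|$ is the number of monomials of degree $j$, it is bijective.
\end{proof}

\subsection{The table for one block}\label{app:block}

Let $V$ be the space of polynomials in $m$ variables over $\F_q$ of degree less than $sq$. Its dimension is $K=\prod_{l=0}^{m-1}\frac{sq+l}{l+1}$. Each factor lies between $q$ and $sq$, so
\begin{equation}\label{eq:K}
q^m\le K\le(sq)^m\le s^{6m^2}.
\end{equation}
Let $\Phi$ be the family of functionals $f\mapsto\partial^\alpha f(p)$ on $V$, indexed by $p\in\F_q^m$ and $|\alpha|<s$. Their values form a codeword of a multiplicity code \cite{KSY}. The next lemma restates the rate of this code.

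\begin{lemma}[Minimal data and redundant entries]\label{lem:rate}
There is a partition $\Phi=\Phi_0\cup\Phi_1$ such that $\Phi_0$ is a basis of the dual space of $V$ and $|\Phi_1|\le\eta K$, where $\eta:=2m^2/s$.
\end{lemma}

\begin{proof}
We first show that $\Phi$ spans the dual space. Let $0\ne f\in V$. Repeated division gives
\[
f(y)=\sum_{|\beta|<s}f_\beta(y)\prod_{c=1}^m(y_c^q-y_c)^{\beta_c},
\]
where each $f_\beta$ has degree less than $q$ in every variable. Choose $\beta$ with $f_\beta\ne0$ and $|\beta|$ minimal, and choose $p\in\F_q^m$ with $f_\beta(p)\neq0$. Since $(p_c+u_c)^q-(p_c+u_c)=u_c^q-u_c$, the term with index $\beta'$ in $f(p+u)$ is divisible by $u^{\beta'}$. Hence $\partial^\beta f(p)=(-1)^{|\beta|}f_\beta(p)\ne0$.

So $\Phi$ contains a basis $\Phi_0$. Finally,
\[
\frac{|\Phi|}{K}=\prod_{l=0}^{m-1}\frac{q(s+l)}{sq+l}\le\Bigl(1+\frac ms\Bigr)^m\le1+\frac{2m^2}s. \qedhere
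\]
\end{proof}

The protocol needs derivatives of order beyond $s$, and adding them to $\Phi$ would destroy this bound. We infer them from directional derivatives instead, as is done in automatic differentiation \cite{GUW}.

\begin{lemma}[Inference of higher derivatives]\label{lem:infer}
For $p\in\F_q^m$ and $|\alpha|<s^2$, the functional $f\mapsto\partial^\alpha f(p)$ on $V$ is a linear combination of at most $qs^{3m}$ members of $\Phi$.
\end{lemma}

\begin{proof}
Let $j=|\alpha|$ and $v\in\mathcal X^j$. The univariate polynomial $f(p+\tau v)$ has degree less than $sq$. By Hermite interpolation, it is a linear function of its Taylor coefficients of order less than $s$ at the $q$ points $\tau\in\F_q$. These are linear combinations of the values $\partial^\beta f(p+\tau v)$ with $|\beta|<s$, of which there are at most $qs^m$.

The coefficient of $\tau^j$ in $f(p+\tau v)$ is the value at $v$ of the homogeneous polynomial $\sum_{|\beta|=j}\partial^\beta f(p)u^\beta$. Since $j<s^2<q$, Lemma \ref{lem:layer} recovers $\partial^\alpha f(p)$ linearly from these values. The number of directions is $|\mathcal X^j|\le(j+1)^m\le s^{2m}$.
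\end{proof}

\subsection{The table for many blocks}\label{app:table}

Let $b\ge1$ be minimal with $K^b\ge n$, so that $K^b\le Kn$. The space $V^{\otimes b}$ consists of the polynomials in $b$ blocks of $m$ variables that have degree less than $sq$ in each block. A tuple $\varphi\in\Phi^b$ acts on it as the tensor product of its entries. This is again a derivative at a point, $\varphi(F)=\partial^\beta F(p)$, with $p\in\F_q^{mb}$ and $|\beta|<sb$.

The set $\Phi_0^b$ is a basis of the dual space of $V^{\otimes b}$. We index the database by this set and regard its bits as elements of $\F_q$. Then there is a unique $F\in V^{\otimes b}$ with
\begin{equation}\label{eq:F}
\varphi(F)=x_\varphi\qquad\text{for all }\varphi\in\Phi_0^b .
\end{equation}
We say that $\varphi\in\Phi^b$ lies in layer $l$ if exactly $l$ of its entries belong to $\Phi_1$. The extra bits are the values $\varphi(F)$ on all layers $l>b/m$, each written with $\lceil\log_2q\rceil$ bits.

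\begin{lemma}[Stored and inferred layers]\label{lem:store}
There are $O(n^{1-1/(12m^3)})$ extra bits. Every value $\varphi(F)$ with $\varphi\in\Phi^b$ is either stored or a linear combination of at most $K^{b/m}$ database bits.
\end{lemma}

\begin{proof}
Let $\lambda:=1/(m\eta)=s/(2m^3)\ge1$. The number of stored values is at most
\[
K^b\sum_{l>b/m}\binom bl\eta^l\le K^b\lambda^{-b/m}(1+\lambda\eta)^b\le K^b\Bigl(\frac{2em^3}{s}\Bigr)^{b/m}\le K^bs^{-b/(2m)},
\]
where the last step uses $\sqrt s\ge8m^3$. By \eqref{eq:K}, this is at most $(K^b)^{1-1/(12m^3)}$.

If $\varphi$ lies in a layer $l\le b/m$, expand each of its $l$ entries from $\Phi_1$ in the basis $\Phi_0$. By \eqref{eq:F}, this writes $\varphi(F)$ as a combination of at most $K^l$ database bits.
\end{proof}

\subsection{The protocol and its cost}\label{app:protocol}

Let the wanted bit be $x_\varphi=\partial^\beta F(p)$. As in \cite{WY}, the client hides the point $p$ on a random curve.

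\begin{protocol}[Retrieval with little work]\label{alg:many}\leavevmode
\begin{enumerate}
\item The client draws $u_1,\dots,u_t\in\F_q^{mb}$ uniformly and sets $r(\tau):=p+\tau u_1+\dots+\tau^tu_t$. It sends $r(\tau)$ to server $\tau\in\F_q\setminus\{0\}$.
\item Server $\tau$ returns $\partial^\alpha F(r(\tau))$ for all $|\alpha|\le3tsb$.
\item The client reconstructs the univariate polynomial $G(\tau):=\partial^\beta F(r(\tau))$ and outputs $G(0)$.
\end{enumerate}
\end{protocol}

\begin{proof}[Proof of Theorem \ref{thm:many}]
\emph{Privacy.} For distinct nonzero $\tau_1,\dots,\tau_t$, the matrix $(\tau_j^l)_{j,l=1}^t$ is invertible. Hence any $t$ queries are jointly uniform, whatever $p$ is. The queries do not involve $\beta$.

\emph{Correctness.} Put $\sigma:=2tsb$. The degree of $G$ is less than $tsqb\le\sigma(q-1)$. For $\tau\ne0$ and a formal variable $z$,
\[
G(\tau+z)\equiv\sum_{|\alpha|<\sigma}\partial^\alpha\partial^\beta F(r(\tau))\,\bigl(r(\tau+z)-r(\tau)\bigr)^\alpha\pmod{z^\sigma}.
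\]
Here $|\alpha|+|\beta|\le3tsb$. By \eqref{eq:hasse}, the client can compute the right-hand side from the answer of server $\tau$. It thus knows $G$ to order $\sigma$ at $q-1$ points, which determines $G$. The output is $G(0)=\partial^\beta F(p)=x_\varphi$.

\emph{Communication.} The number of derivatives in an answer is
\begin{equation}\label{eq:answer}
\binom{mb+3tsb}{mb}\le\Bigl(e\Bigl(1+\frac{3ts}m\Bigr)\Bigr)^{mb}\le s^{2mb}.
\end{equation}
By \eqref{eq:q} and \eqref{eq:K}, this is at most $K^{b/m}=O(n^\eps)$. The queries have $O(\log n)$ bits.

\emph{Work.} Split a multi-index $\alpha$ with $|\alpha|\le3tsb$ into its blocks $\alpha_1,\dots,\alpha_b$. The derivative $\partial^\alpha$ at the query point is the tensor product of the corresponding $b$ functionals on $V$. Fewer than $b/m$ blocks have $|\alpha_c|>3tsm$. In each of these, we expand the functional in the basis $\Phi_0$, which takes at most $K$ terms. All other blocks have $|\alpha_c|<s^2$, so Lemma \ref{lem:infer} gives an expansion in $\Phi$ with at most $qs^{3m}$ terms.

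Consequently, $\partial^\alpha F(r(\tau))$ is a linear combination of at most $K^{b/m}(qs^{3m})^b$ values $\varphi'(F)$ with $\varphi'\in\Phi^b$. By Lemma \ref{lem:store}, each of them is obtained by inspecting at most $\lceil\log_2q\rceil K^{b/m}$ bits. Together with \eqref{eq:answer}, the work of one server is at most
\[
\lceil\log_2q\rceil\,K^{2b/m}(qs^{5m})^b\le\lceil\log_2q\rceil\,K^{2b/m}q^{2b}\le\lceil\log_2q\rceil\,K^{4b/m}=O(n^\eps).
\]
The number of servers does not depend on $n$, so the total work is $O(n^\eps)$ as well. The bound on the extra bits is Lemma \ref{lem:store}, and $m\le5/\eps$ gives $\delta\ge\eps^3/1500$.
\end{proof}

\end{document}
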